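\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\RPhi}{\mathrm{R}\Phi}
\newcommand{\ABV}{\mathrm{ABV}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ii}{\mathbf{i}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[ABV-packets and the semicanonical basis]{Proof of the conjecture on characteristic cycles and the semicanonical basis: ABV-packets of $p$-adic general linear groups}
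\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ABV-packet of an arbitrary Langlands parameter of a $p$-adic general linear group. The signed sum of its members is a vector in Lusztig's dual semicanonical basis, so its Jacquet modules are given by Euler characteristics of varieties of flags. This proves, for all quivers of type $A$, the conjecture of Geiss--Leclerc--Schr\"oer on characteristic cycles, in the exact form stated by Deng and Xu.
\end{abstract}

\maketitle

\section{Introduction}

Microlocal geometry attaches a finite set of irreducible representations, called an ABV-packet, to every Langlands parameter of a $p$-adic group \cite{ABV,Vog,CFMMX}. Vogan's conjecture says what this set is when the parameter comes from an Arthur parameter. It makes no prediction for the other parameters, which are the great majority. In this paper we describe the ABV-packets of $\GL_n(F)$ for all Langlands parameters.

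\subsection{Vogan varieties}\label{intro vogan}
Let $F$ be a $p$-adic field and let $\lambda$ be an infinitesimal parameter of $\GL_n(F)$, that is, an $n$-dimensional semisimple representation of the Weil group. Label its distinct irreducible constituents $\sigma_i$ by integers, so that $\sigma_j\cong\sigma_i\otimes|\cdot|$ if and only if $j=i+1$. Let $\rho_i$ be the supercuspidal representation corresponding to $\sigma_i$. Set
\[
E_i=\Hom(\sigma_i,\lambda),\qquad E=\bigoplus_iE_i,\qquad V=\bigoplus_i\Hom(E_i,E_{i+1}),\qquad H=\prod_i\GL(E_i).
\]
Equivalence classes of Langlands parameters $\phi$ with infinitesimal parameter $\lambda$ correspond to the $H$-orbits $C_\phi$ in the Vogan variety $V$. We write $\pi_C$ for the irreducible representation attached to an orbit $C$, and $\IC(C)$ for the simple perverse sheaf.

\subsection{ABV-packets}
The trace pairing identifies $V^*$ with $\bigoplus_i\Hom(E_{i+1},E_i)$. The variety
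\[
\Lambda=\{(x,\xi)\in V\times V^*: x\xi=\xi x\}
\]
is the union of the conormal bundles $\Lambda_C$ of the orbits. Let $m_C(C')$ be the multiplicity of $\overline{\Lambda}_C$ in the characteristic cycle of $\IC(C')$. For $C=C_\phi$, the ABV-packet of $\phi$ and its virtual representation are
\begin{equation}\label{eta}
\Pi^\ABV_\phi=\{\pi_{C'}: m_C(C')\neq0\},\qquad
\eta_\phi=\sum_{C'}(-1)^{\dim C'-\dim C}\,m_C(C')\,[\pi_{C'}].
\end{equation}
This is Vogan's definition; it is recast in terms of vanishing cycles in \cite{CFMMX}. Clearly $\eta_\phi$ determines both the packet and the multiplicities.

If $\phi$ is of Arthur type, then $\eta_\phi=[\pi_C]$. Cunningham and Ray proved this first for irreducible Arthur parameters \cite{CR1} and then in general \cite{CR2}. Lo gave another proof \cite{Lo}, and classical groups are treated in \cite{CHL}. Droschl recently obtained the same conclusion whenever $\overline\Lambda_C$ contains an open $H$-orbit \cite[Theorem 4.2]{Dro}. It fails in general: the singularity of Kashiwara and Saito \cite{KS} gives a packet with two members for $\GL_{16}$ \cite{CFK}.

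\subsection{The semicanonical basis}\label{intro semican}
Let $\ii=(i_1,\dots,i_d)$ be a word in which each $i$ occurs $\dim E_i$ times. For $(x,\xi)\in\Lambda$, let $\Fl_\ii(x,\xi)$ be the projective variety of flags of graded subspaces
\[
0=E^0\subset E^1\subset\dots\subset E^d=E
\]
that are stable under $x$ and $\xi$ and for which $E^k/E^{k-1}$ is a line in degree $i_k$. Let $\mathcal M$ be the space of functions on $\Lambda$ spanned by the Euler characteristics $\chi(\Fl_\ii(x,\xi))$. Lusztig \cite{Lu00} identified $\mathcal M$ with a weight space of the enveloping algebra $U(\mathfrak n)$ of type $A$. He showed that it has a unique basis $\{f_C\}$, the \emph{semicanonical basis}, such that the generic value of $f_C$ on $\Lambda_{C'}$ is $\delta_{CC'}$. Throughout, ``generic'' refers to a dense Zariski open subset.

Restriction to $\xi=0$ identifies $\mathcal M$ with the space of $H$-invariant functions on $V$. The element $b_C$ of the canonical basis \cite{Lu90}, specialized at $q=1$, restricts to $x\mapsto(-1)^{\dim C}\chi(\IC(C)_x)$. All of these geometric definitions make sense for a quiver of type $A$ with any orientation.

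Geiss, Leclerc and Schr\"oer \cite[Section 1.5]{GLS} conjectured that $f_C$ occurs in $b_{C'}$ exactly when $m_C(C')\ne0$. This is an analogue of a conjecture of Lusztig on Weyl groups \cite{Lu97}. Deng and Xu \cite{DX} stated it as an equality of coefficients, proved it for the quiver $A_2$, and reduced type $A$ to the vanishing of the Euler characteristics of certain nearby cycles.

\subsection{Main results}
For a virtual representation $\eta$, let $[\eta:\ii]$ be the multiplicity of $\rho_{i_1}\otimes\dots\otimes\rho_{i_d}$ in its normalized Jacquet module for the corresponding upper triangular parabolic subgroup.

\begin{maintheorem}[Theorem \ref{packets}]
Let $\phi$ be any Langlands parameter of $\GL_n(F)$ and let $(x,\xi)$ be a generic point of $\Lambda_{C_\phi}$. Then $\eta_\phi$ is the unique virtual representation with infinitesimal parameter $\lambda$ such that
\[
[\eta_\phi:\ii]=\chi(\Fl_\ii(x,\xi))\qquad\text{for every word }\ii.
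\]
\end{maintheorem}

\begin{maintheorem}[Theorem \ref{bases}]
For every quiver of type $A$ and every orbit $C'$,
\[
b_{C'}=\sum_C(-1)^{\dim C'-\dim C}\,m_C(C')\,f_C.
\]
The restriction of $f_C$ to $V$ is the local Euler obstruction of $\overline C$.
\end{maintheorem}

The number $m_C(C')$ is the dimension of a space of vanishing cycles, and this space carries a monodromy operator $T$. A theorem of A'Campo shows quickly that Euler characteristics of varieties of flags compute the \emph{trace} of $T$. The substance of the paper is the following result, which turns the trace into a dimension.

\begin{maintheorem}[Theorem \ref{unipotent}]
For quivers of type $A$, the microlocal monodromy $T$ is unipotent.
\end{maintheorem}

In Section \ref{monodromy} we define $T$ and compute its trace. In Section \ref{quiver} we pass to graded quiver varieties, whose defining equation leads to the function $\tr(XYZ-YXZ)$. In Section \ref{twisted} we insert a further variable $g$ and show that $\tr(gXYZ-YXZ)$ has unipotent monodromy at every point. Sections \ref{limits} and \ref{proof} show that, for a generic covector, the original problem degenerates to this one without losing any vanishing cycles. We return to ABV-packets in Section \ref{final}.

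Several ideas are borrowed. Computing characteristic cycles on Lusztig's varieties of flags is the approach of \cite{DX}. The function $\tr(XYZ-YXZ)$, and the localization of Milnor fibres by torus actions, are familiar from Donaldson--Thomas theory \cite{BF}. Matrix problems like the one in Section \ref{twisted} are used by Burban and Drozd \cite{BD} to study the singularity $xyz=0$, and the last step of that section is modelled on the tower construction in low-dimensional topology.

\section{Microlocal monodromy}\label{monodromy}

From here until Theorem \ref{packets}, $V$ is the space of representations on $E$ of a quiver of type $A$ with arbitrary orientation. Sheaves have complex coefficients.

\subsection{Vanishing cycles}
We normalize $\RPhi_fK$ as the cone, shifted by $[-1]$, of the map from $K|_{f^{-1}(0)}$ to the nearby cycles. It carries the monodromy $T$ and commutes with proper direct images. For a complex of vector spaces with an action of $T$, let $\chi_\zeta$ be the Euler characteristic of the generalized $\zeta$-eigenspace of its cohomology. The value of $\chi_\zeta$ on the cohomology of $\RPhi_fK$ over a compact variety is the integral, with respect to the Euler characteristic, of its values on the stalks. For the constant sheaf, these values do not change if we pull $f$ back along a submersion, or add to $f$ a nondegenerate quadratic form in an even number of new variables.

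Let $f$ be a function on a smooth variety $A$ with $f(a)=0$. For $m\geq1$, let $L_m(f,a)$ be the Lefschetz number of $T^m$ on the Milnor fibre at $a$. A'Campo \cite{AC} proved that $L_1(f,a)=0$ if $df(a)=0$. For a regular function $f$, Denef and Loeser \cite[Theorem 1.1]{DL} proved that
\begin{equation}\label{jets}
L_m(f,a)=\chi\{\gamma\in A(\CC[s]/s^{m+1}):\gamma(0)=a,\ f(\gamma)=s^m\}.
\end{equation}

\begin{lemma}\label{torus}
Let $a$ be a critical point of a regular function $f$, with $f(a)=0$. Let $\CC^\times$ act on $A$ and fix $a$.
\begin{enumerate}
\item If $f$ is invariant, then $L_m(f,a)$ is unchanged when $f$ is restricted to the fixed locus.
\item If $f(z\cdot y)=zf(y)$ for all $z\in\CC^\times$, then $L_m(f,a)=0$ for all $m\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A variety with a $\CC^\times$-action has the same Euler characteristic as its fixed locus. Applied to \eqref{jets}, this gives (1). For (2), act on the variety in \eqref{jets} by $\gamma(s)\mapsto z^{-m}\cdot\gamma(zs)$. In local coordinates at $a$ that are weight vectors, a fixed jet has the form $vs^m$. Then $f(\gamma)=df(a)(v)s^m=0$, so there are no fixed points.
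\end{proof}

\subsection{Morse groups}
Let $(x,\xi)\in\Lambda_C$ be generic. Choose a germ $S$ of a complex submanifold at $x$ with $T_xV=T_xC\oplus T_xS$, and a holomorphic function $f$ on $S$ with $f(x)=0$ and $df(x)=\xi|_{T_xS}$. For an $H$-equivariant constructible complex $K$ on $V$, set
\[
\Phi_C(K)=\bigl(\RPhi_f(K|_S)\bigr)_x .
\]
By stratified Morse theory \cite[Part II]{GM}, \cite{KSch}, its cohomology and the operator $T$ are independent of the choices, up to isomorphism. We call $T$ the \emph{microlocal monodromy}. The complex $\Phi_C(\IC(C'))$ has cohomology only in degree $-\dim C$, where it has dimension $m_C(C')$.

Stabilizers in $H$ are connected. The class of $K$ in the Grothendieck group is therefore determined by the function $x\mapsto\chi(K_x)$, and $\chi_\zeta\Phi_C(K)$ depends linearly on this function.

Let $\widetilde V_\ii$ be the smooth variety of pairs $(x,E^\bullet)$ with $E^\bullet\in\Fl_\ii(x,0)$. Let $p:\widetilde V_\ii\to V$ be the projection and set $K_\ii=Rp_*\CC$. By Section \ref{intro semican}, the functions $x\mapsto\chi((K_\ii)_x)=\chi(\Fl_\ii(x,0))$ span the invariant functions on $V$.

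\begin{lemma}\label{trace}
For generic $(x,\xi)\in\Lambda_C$, we have $\sum_\zeta\zeta\,\chi_\zeta\Phi_C(K_\ii)=\chi(\Fl_\ii(x,\xi))$.
\end{lemma}
\begin{proof}
By equivariance, $p^{-1}(S)$ is smooth. The left side is the integral over $p^{-1}(x)$ of the Lefschetz number of $T$ on the stalks of $\RPhi_{f\circ p}\CC$. This number is $0$ at a regular point of $f\circ p$. At a critical point it is $1-L_1=1$.

The image of $dp$ at $(x,E^\bullet)$ is the sum of $T_xC$ and the space of elements of $V$ that preserve $E^\bullet$. The covector $\xi$ annihilates the first space. It annihilates the second if and only if it preserves $E^\bullet$. So the critical points in $p^{-1}(x)$ form the variety $\Fl_\ii(x,\xi)$.
\end{proof}

\section{From Vogan varieties to graded quiver varieties}\label{quiver}

Let $B$ and $N$ be finite-dimensional $\ZZ^2$-graded vector spaces, and let $G_B=\prod_p\GL(B_p)$. Consider maps
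\[
X,Y:B\to B,\qquad I:N\to B,\qquad J:B\to N,
\]
with $\deg X=(1,-1)$, $\deg Y=(-1,-1)$ and $\deg I=\deg J=(0,-1)$. Set $\mu=XY-YX+IJ$. Let $\MM_0(B,N)$ be the affine quotient of $\mu^{-1}(0)$ by $G_B$. Let $\MM(B,N)$ be the quotient of the open subset of $\mu^{-1}(0)$ where the image of $I$ generates $B$ under $X$ and $Y$. After transposing all maps, these are Nakajima's graded quiver varieties of type $A$ \cite{Nak}. We use three known facts.

\begin{enumerate}
\item[(Q1)] The map $\mu$ is a submersion wherever the image of $I$ generates $B$. The variety $\MM(B,N)$ is smooth, and $\varpi:\MM(B,N)\to\MM_0(B,N)$ is projective. The ring of functions on $\MM_0(B,N)$ is generated by the matrix entries of $JuI$, where $u$ is a word in $X$ and $Y$. See \cite{Nak} and \cite[Section 2]{LP}.

\item[(Q2)] There are a graded space $N_V$ and, for each orbit $C\subseteq V$, a graded space $B_C$ with the following properties. The $B_C$ are pairwise non-isomorphic. Each $\MM_0(B_{C'},N_V)$ is a closed subvariety of $V$, and $\varpi:\MM(B_{C'},N_V)\to V$ is $H$-equivariant. Its fibre over $x\in C$ is a point if $C=C'$, and is empty unless $\dim B_C\le\dim B_{C'}$ in every degree. This follows from the identification of $V$ and its orbits with a graded quiver variety and its strata \cite[Theorem 9.11]{HL}; see also \cite{LP}.

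\item[(Q3)] If this fibre is non-empty, there are graded spaces $B$ and $N$ such that, over an analytic neighbourhood of $x$, the map $\MM(B_{C'},N_V)\to\MM_0(B_{C'},N_V)$ is isomorphic to
\[
1\times\varpi:C\times\MM(B,N)\to C\times\MM_0(B,N)
\]
over a neighbourhood of $(x,0)$. The orbit $C$ corresponds to $C\times\{0\}$. This is the transversal slice theorem \cite[Section 3.3]{Nak}; for the graded version see \cite{KQ}.
\end{enumerate}

Since $XY-YX=-IJ$, the words $u=X^aY^b$ suffice in (Q1). Note also that $\varpi^{-1}(0)$ is the locus $J=0$. Let $\Xi$ be the finite-dimensional vector space of families $\xi=(\xi_u)$, where $u=X^aY^b$ with $a,b\ge0$, and $\xi_u\in\End(N)$ has degree opposite to that of $JuI$. Set
\[
f_\xi=\sum_u\tr(\xi_uJuI).
\]

\begin{lemma}\label{reduction}
Suppose that, for all $B$ and $N$, for generic $\xi\in\Xi$ and for all $\zeta\neq1$,
\begin{equation}\label{goal}
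\chi_\zeta\, R\Gamma\bigl(\varpi^{-1}(0),\RPhi_{f_\xi}\CC_{\MM(B,N)}\bigr)=0 .
\end{equation}
Then $T$ is unipotent on $\Phi_C(\IC(C'))$ for all orbits $C$ and $C'$.
\end{lemma}
\begin{proof}
Let $K$ be the direct image on $V$ of the constant sheaf on $\MM(B_{C'},N_V)$, and let $x\in C$ lie in its support. Extend the projection to $C$ in (Q3) to a neighbourhood of $x$ in $V$. Its fibre $S$ through $x$ is a slice to $C$, and it meets $\MM_0(B_{C'},N_V)$ in the germ of $\MM_0(B,N)$ at $0$.

Let $\mathfrak m$ be the maximal ideal of this germ. Both $T_x^*S$ and $\Xi$ map linearly onto $\mathfrak m/\mathfrak m^2$. So for generic $\xi\in\Xi$, the function $f_\xi$ extends to a function on $S$ whose differential at $x$ is generic. Now \eqref{goal} says that $\chi_\zeta\Phi_C(K)=0$ for $\zeta\ne1$.

By the triangularity in (Q2), the complexes $K$ span the Grothendieck group. Hence $\chi_\zeta\Phi_C(\IC(C'))=0$ for $\zeta\ne1$. The cohomology of $\Phi_C(\IC(C'))$ lies in a single degree, so $\zeta$ is not an eigenvalue.
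\end{proof}

\section{Lemma about the twisted potential}\label{twisted}

Keep $X$ and $Y$ as above. Let $Z\in\End(B)$ have degree $(0,2)$ and let $g\in\End(B)$ have degree $(0,0)$. The \emph{twisted potential} is the function
\[
W(X,Y,Z,g)=\tr(gXYZ-YXZ).
\]
It is essential that $g$ is one of the variables.

\begin{lemma}\label{mainlemma}
At every point of $W^{-1}(0)$ where $g$ is invertible, the monodromy on the cohomology of the Milnor fibre of $W$ is unipotent.
\end{lemma}

We shall show that, at each critical point $a$ where $g$ is invertible,
\begin{equation}\label{lefschetz}
L_m(W,a)=0\qquad\text{for all }m\ge1 .
\end{equation}
This implies the lemma. Indeed, for $\zeta\ne1$ the generalized $\zeta$-eigenspace of the nearby cycles of $W$ is a shifted perverse sheaf supported on the critical locus. By \eqref{lefschetz}, all its stalks have Euler characteristic zero. A nonzero perverse sheaf has nonzero Euler characteristic at a generic point of its support, so this sheaf vanishes.

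\subsection{Separating the triangles}
Regard $(X,Y,Z)$ as a representation $(b_e)$ of the quiver with vertex set $\ZZ^2$ and three arrows, of types $X$, $Y$ and $Z$, leaving each vertex. We write $s(e)$ and $t(e)$ for the source and target of an arrow $e$. The terms of $\tr(gXYZ)$ and $\tr(YXZ)$ are indexed by oriented triangles $\Delta$, which we call positive and negative respectively. Each arrow lies in exactly one triangle of each sign. We keep all triangles that meet the support of $B$, including those with a zero space at some vertex.

For $e\in\Delta$, introduce variables $h_{\Delta,e}\in\GL(B_{t(e)})$ and $k_{\Delta,e}\in\GL(B_{s(e)})$, and set
\[
W'=\sum_\Delta\pm\tr\prod_{e\in\Delta}b_{\Delta,e},\qquad b_{\Delta,e}=h_{\Delta,e}\,b_e\,k_{\Delta,e}.
\]
The effect of these variables is to insert an independent invertible matrix at each corner of each triangle. At a vertex $p$, the six ends of arrows and the six corners alternate in a single cycle. Multiplying the arrows by elements of $\GL(B_p)$, one end after another, we can make five of the six corner matrices equal to $1$. The sixth becomes the component of $g$ at $p$. Thus $W'$ is the pull-back of $W|_{\det g\neq0}$ along a surjective submersion, and it is enough to prove \eqref{lefschetz} for $W'$.

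Fix a critical point of $W'$, and let $M_\Delta$ be the representation $(b_{\Delta,e})$ of the triangle $\Delta$ at that point. Differentiating with respect to $k_{\Delta,e}$ shows that every path of length three acts by zero on $M_\Delta$. So $M_\Delta$ is a direct sum of uniserial representations of lengths $1$, $2$ and $3$.

Let $K_e$, $R_e$ and $C_e$ be the kernel, image and cokernel of $b_e$ at the critical point. Near that point, $b_e$ is parametrized submersively as $h'(1\oplus c_e)k'$, where $h'$ and $k'$ are isomorphisms, $1$ is the identity of $R_e$, and $c_e\in\Hom(K_e,C_e)$ is small. Absorb $h'$ and $k'$ into the variables $h_{\Delta,e}$ and $k_{\Delta,e}$. We may then replace $W'$ by the germ of
\begin{equation}\label{local}
W''=\sum_\Delta\pm\tr\prod_{e\in\Delta}h_{\Delta,e}\,(1\oplus c_e)\,k_{\Delta,e}
\end{equation}
at a critical point where all $c_e=0$. Here $k_{\Delta,e}:B_{s(e)}\to R_e\oplus K_e$ and $h_{\Delta,e}:R_e\oplus C_e\to B_{t(e)}$ are isomorphisms. Different triangles now share only the variables $c_e$.

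The base point identifies the kernel and cokernel of $e$ on $M_\Delta$ with $K_e$ and $C_e$. We call the representations $M_\Delta$, together with these identifications, the \emph{gluing datum}.

\begin{lemma}\label{datum}
Up to isomorphism, the germ \eqref{local} depends only on the isomorphism class of the gluing datum.
\end{lemma}
\begin{proof}
Changing bases at the three corners of $\Delta$ does not change its trace. So we need only compare two base values of $(h_{\Delta,e},k_{\Delta,e})$ that give the same map $b_{\Delta,e}$ and the same identifications. They differ by a change of basis in $R_e$ and by changes of the complements to the kernel and to the image. The first commutes with $1\oplus c$. The other two are realized by the changes of variables
\[
(h,k)\mapsto\left(h\begin{pmatrix}1&0\\-cv&1\end{pmatrix},\begin{pmatrix}1&0\\v&1\end{pmatrix}k\right),\qquad
(h,k)\mapsto\left(h\begin{pmatrix}1&v'\\0&1\end{pmatrix},\begin{pmatrix}1&-v'c\\0&1\end{pmatrix}k\right),
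\]
where $v:R_e\to K_e$ and $v':C_e\to R_e$ are constant. Both preserve $h(1\oplus c)k$.
\end{proof}

\subsection{Blocks, strands and cycles}
The socle of $M_\Delta$ is $\bigoplus_{e\in\Delta}K_e$, and its top is $\bigoplus_{e\in\Delta}C_e$. A \emph{block} is a direct sum of copies of one uniserial representation; its \emph{type} is that representation, together with its triangle.

\begin{lemma}\label{bands}
Each $M_\Delta$ can be decomposed into blocks, and each $K_e$ and $C_e$ into subspaces called \emph{strands}, so that the following hold.
\begin{enumerate}
\item The socle and the top of each block are strands. Each strand belongs in this way to one positive block and one negative block.
\item The graph whose vertices are the blocks and whose edges are the strands is a disjoint union of cycles. Along each cycle, the cyclic sequence of types is not a repetition of a shorter sequence.
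\end{enumerate}
\end{lemma}
\begin{proof}
Uniserial representations with a given socle are totally ordered by inclusion, and those with a given top are totally ordered by surjection. A map between uniserial representations is nonzero on socles only if it is injective, and nonzero on tops only if it is surjective.

A gluing datum therefore amounts to one invertible matrix for each $K_e$ and each $C_e$. Its rows are divided into stripes by the positive types and its columns by the negative types, and each set of stripes is totally ordered. Isomorphisms act by adding rows or columns of one stripe to those of a later stripe, and by changing basis simultaneously in the socle stripe and the top stripe of one type.

This is the matrix problem of a bunch of chains. Every representation of a bunch of chains is a direct sum of strings and bands; see \cite{Bon} and \cite[Appendix B]{DG}. A band is given by a non-periodic cyclic word in the stripes, with consecutive letters joined by invertible square matrices of one size. Here each stripe is paired with another, so the end of a string would give a zero row or column. Our matrices are invertible, so only bands occur.
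\end{proof}

By Lemma \ref{datum}, we may assume that the base values of $h_{\Delta,e}$ and $k_{\Delta,e}$ are compatible with the decomposition of $M_\Delta$ into blocks. For strands $\alpha\subseteq K_e$ and $\beta\subseteq C_e$, write $c_{\beta\alpha}$ for the corresponding component of $c_e$.

\subsection{Torus actions}
Let $\kappa\in\{0,1\}$. Set $\kappa_e=\kappa$ if $e$ has type $Z$, and $\kappa_e=0$ otherwise.

\begin{definition}
A \emph{$\kappa$-weighting} assigns an integer weight to each layer of each block, so that an arrow $e$ acting nontrivially on the block lowers the weight by $\kappa_e$. The weight of the top of each block can be chosen freely. A strand $\alpha$ receives weights $\wt^+(\alpha)$ and $\wt^-(\alpha)$ from its two blocks. We set $d(\alpha)=\wt^+(\alpha)-\wt^-(\alpha)$.
\end{definition}

A weighting grades the three spaces of $M_\Delta$. Transport the gradings to $R_e\oplus K_e$ and $R_e\oplus C_e$ by the base values of $k_{\Delta,e}$ and $h_{\Delta,e}$. Let $z\in\CC^\times$ act on $h_{\Delta,e}$ and $k_{\Delta,e}$ by conjugation according to these gradings, and on $c_e$ by $z^{\kappa_e}$ times conjugation. This action fixes the base point, and it acts on $h_{\Delta,e}(1\oplus c_e)k_{\Delta,e}$ by $z^{\kappa_e}$ times conjugation. So it multiplies the term of $\Delta$ in \eqref{local} by $z^\kappa$. The two triangles containing $e$ give $c_{\beta\alpha}$ the weights $\kappa_e+\wt^\pm(\beta)-\wt^\pm(\alpha)$. These agree exactly when $d(\alpha)=d(\beta)$.

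Let $\mathcal Q$ be a partition of the set of strands such that the strands in each class lie at one arrow. Let $A_{\mathcal Q}$ be the smooth subvariety defined by $c_{\beta\alpha}=0$ for $\alpha$ and $\beta$ in different classes. Call a weighting \emph{admissible} for $\mathcal Q$ if $d$ is constant on each class. An admissible $\kappa$-weighting defines an action on $A_{\mathcal Q}$ for which $W''$ has weight $\kappa$.

Given an admissible $0$-weighting, refine $\mathcal Q$ to $\mathcal Q'$ by separating strands with different values of $\wt^+$. The action has the same fixed locus on $A_{\mathcal Q}$ and on $A_{\mathcal Q'}$. By Lemma \ref{torus}(1), the restrictions of $W''$ to these two varieties have the same numbers $L_m$. Begin with the partition by arrows, and repeat this refinement until it is no longer possible. We reach a partition $\mathcal Q$ such that
\begin{equation}\label{terminal}
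\text{for every admissible $0$-weighting, $\wt^+$ and $\wt^-$ are constant on each class.}
\end{equation}
By Lemma \ref{torus}(2), the next lemma completes the proof of \eqref{lefschetz}, and hence of Lemma \ref{mainlemma}.

\begin{lemma}
A partition satisfying \eqref{terminal} has an admissible $1$-weighting.
\end{lemma}
\begin{proof}
A $0$-weighting that is constant on each cycle is admissible. So each class lies in a single cycle, and we may treat the cycles separately.

Suppose that the cycle contains a block of length three. Its socle $\alpha$ and its top $\beta$ lie at the same arrow, and the block contributes to $W''$ a nonzero linear term in $c_{\beta\alpha}$. The base point is critical, so the other triangle must cancel this term. This forces $\alpha$ and $\beta$ to be the socle and top of one block of length three in the other triangle. The cycle then consists of these two blocks. The paths from top to socle in the two blocks use the same two letters. If we give the two tops the same weight, we get $d(\alpha)=d(\beta)=0$, as required.

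In any other cycle, the two strands of each block lie at different arrows, and hence in different classes. Form a quotient graph $\mathcal G$ of the cycle by identifying the strands in each class, matching positive ends with positive ends and negative ends with negative ends. The cycle maps onto $\mathcal G$ without backtracking. So $\mathcal G$ is connected and has no vertex of valence one.

Orient the edges of $\mathcal G$ from negative to positive. An integral $1$-cochain on $\mathcal G$ whose pull-back to the cycle is a coboundary is the function $d$ of an admissible $0$-weighting. By \eqref{terminal}, the weights descend to the vertices of $\mathcal G$, so the cochain is a coboundary on $\mathcal G$. Thus $H^1(\mathcal G,\ZZ)$ embeds in $\ZZ$. It follows that $\mathcal G$ is a circle and that the cycle is a covering of it.

Going round the cycle, we cross all top strands in one direction relative to their orientation, and all socle strands in the other. A deck transformation therefore preserves the arrow at which a strand lies, and whether it is a top or a socle. These data determine the types of the blocks. By Lemma \ref{bands}(2), the covering has degree one. So each class in this cycle is a single strand, and every $1$-weighting is admissible on it.
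\end{proof}

\section{Limits of critical points}\label{limits}

Add one more variable $\omega\in\End(B)$, of degree $(0,0)$. From now on, sums over $u$ run over the words $X^aY^b$ and also the word $u=Z$, for which we fix $\xi_Z=1$. Set
\begin{equation}\label{theta}
\Theta=\sum_u\tr(\xi_uJuI)-\tr\bigl((g-1)\omega\bigr).
\end{equation}
The reason for this choice is the identity
\begin{equation}\label{lagrange}
W+\Theta=f_\xi+\tr(Z\mu)+\tr\bigl((g-1)(XYZ-\omega)\bigr).
\end{equation}

\begin{definition}
A point $a=(X,Y,Z,g,\omega,I,J)$ is \emph{stable} if the image of $I$ generates $B$ under $X,Y,Z,g,\omega$. It is \emph{limit critical} for $\xi$ if there are points $a_n\to a$ and nonzero numbers $t_n\to0$ such that $t_n^{-1}dW(a_n)\to-d\Theta(a)$.
\end{definition}

The aim of this section is Lemma \ref{keylemma}, which describes the stable limit critical points for generic $\xi$.

\subsection{A sequence of one-forms}
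For $b\in\{X,Y,Z\}$, the partial derivative of $W$ with respect to $b$ is $D_b^+-D_b^-$, where
\[
D_X^+=YZg,\quad D_Y^+=ZgX,\quad D_Z^+=gXY,\qquad
D_X^-=ZY,\quad D_Y^-=XZ,\quad D_Z^-=YX .
\]
The partial derivative with respect to $g$ is $XYZ$. Let $\Gamma$ be the closure of the set of tuples $(X,Y,Z,g,t,o_X,o_Y,o_Z,\omega)$ with
\[
t\ne0,\qquad o_b=t^{-1}(D_b^+-D_b^-),\qquad \omega=t^{-1}XYZ,
\]
and let $\Gamma_0$ be the locus $t=0$ in $\Gamma$. Set $\ell_b^\pm=t^{-1}D_b^\pm b$ and $r_b^\pm=t^{-1}bD_b^\pm$. Then
\begin{equation}\label{corners}
\ell_b^+-\ell_b^-=o_bb,\qquad r_b^+-r_b^-=bo_b,\qquad b\,\ell_b^\pm=r_b^\pm\, b .
\end{equation}
We also have
\[
r_X^+=\omega g,\quad r_X^-=\ell_Y^-,\quad \ell_Y^+=r_Z^+,\quad r_Z^-=\ell_X^-,\quad \ell_X^+=r_Y^+,\quad r_Y^-=\ell_Z^- .
\]
Following this chain, we see that each of the operators $\ell_b^\pm$ and $r_b^\pm$ is the sum of $\omega g$ and of terms of the form $\pm o_{b'}b'$ and $\pm b'o_{b'}$. In particular, they are regular on $\Gamma$. So are the one-forms
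\[
\theta_j=\sum_b\sum_{i=0}^j\tr\bigl(db\,(\ell_b^+)^i\,o_b\,(r_b^-)^{j-i}\bigr)+\tr\bigl(dg\,\omega(g\omega)^j\bigr),\qquad j\geq0 .
\]

\begin{lemma}\label{forms}
The function $W/t$ is regular on $\Gamma$ and vanishes on $\Gamma_0$. Each $\theta_j$ pulls back to zero along any morphism from a smooth variety to $\Gamma_0$.
\end{lemma}
\begin{proof}
Consider the regular function
\[
G_j=\frac1{j+1}\tr\bigl((r_X^+)^{j+1}-(r_X^-)^{j+1}\bigr)
=\frac{\tr(gXYZ)^{j+1}-\tr(YXZ)^{j+1}}{(j+1)\,t^{j+1}} .
\]
Note that $G_0=W/t$. Differentiate, and use the telescoping identity
\[
D_b^+(bD_b^+)^j-D_b^-(bD_b^-)^j=\sum_{i=0}^j(D_b^+b)^i\,(D_b^+-D_b^-)\,(bD_b^-)^{j-i}.
\]
Where $t\ne0$, this gives
\[
dG_j+(j+1)\,G_j\,\frac{dt}t=\theta_j .
\]
Pull this equation back to a resolution of $\Gamma$ on which $t=0$ is a divisor with simple normal crossings. Taking residues shows that $G_j$ vanishes on each component of the divisor. Then $dG_j$ and $G_j\,dt/t$ both restrict to zero on each component, and so does $\theta_j$. An irreducible smooth variety mapping to $\Gamma_0$ is dominated by a smooth variety on which the map lifts to one of these components. The lemma follows.
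\end{proof}

\subsection{Generic covectors}

\begin{lemma}\label{keylemma}
Let $\xi\in\Xi$ be generic. At every stable limit critical point, $g=1$, $J=0$, and $X,Y,Z,\omega$ are commuting nilpotent operators.
\end{lemma}
\begin{proof}
The function $W$ does not involve $\omega$, $J$ or $I$. So a point is limit critical exactly when
\begin{equation}\label{relations}
g=1,\qquad\sum_uuI\xi_u=0,\qquad\sum_u\xi_uJu=0,
\end{equation}
and $(X,Y,Z,1,0,o_X,o_Y,o_Z,\omega)\in\Gamma_0$, where
\begin{equation}\label{source}
o_b=-\sum_u\ \sum_{u=u'bu''}u''I\xi_uJu' .
\end{equation}
The inner sum is over the occurrences of $b$ in $u$. On $\Gamma_0$ we have $D_b^+=D_b^-$, so $X$, $Y$ and $Z$ commute.

The pairs $(a,\xi)$, with $a$ stable and limit critical for $\xi$, form an algebraic variety. A generic $\xi$ lies outside the images of those components that do not dominate $\Xi$. In a component that does dominate, choose a dense smooth open subset $\Sigma$ on which the projection to $\Xi$ is a submersion. We prove the following statement by induction on $j$.
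\begin{enumerate}
\item[$(*)_j$] On $\Sigma$, we have $JvI=0$ for every word $v$ in $X,Y,Z,\omega$ in which $\omega$ occurs fewer than $j$ times.
\end{enumerate}
There is nothing to prove for $j=0$. Assume $(*)_j$. By \eqref{source}, we have $o_bvI=0$ and $Jvo_b=0$ for all such words $v$. By \eqref{corners} and the remarks after it, each of
\[
\ell_b^\pm-\omega,\qquad r_b^\pm-\omega,\qquad b\omega-\omega b
\]
is a linear combination of words in $X,Y,Z$ with one factor $o_{b'}$ inserted. Now let $v$ be a word in which $\omega$ occurs at most $j$ times. It follows that $vI$ and $Jv$ do not change if we permute the letters of $v$, or replace letters $\omega$ by operators $\ell_b^\pm$ or $r_b^\pm$.

Put $I_i=\omega^iI$ and $J_i=J\omega^i$ for $0\le i\le j$. Then \eqref{relations} gives
\begin{equation}\label{higher}
\sum_uuI_i\xi_u=0,\qquad\sum_u\xi_uJ_iu=0 .
\end{equation}
Substitute \eqref{source} into $\theta_j$. Since $dg=0$ on $\Sigma$, we obtain
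\begin{align*}
\theta_j&=-\sum_{i=0}^j\sum_u\sum_{u=u'bu''}\tr\bigl(\xi_uJu'(r_b^-)^{j-i}\,db\,(\ell_b^+)^iu''I\bigr)\\
&=-\sum_{i=0}^j\sum_u\tr\bigl(\xi_uJ_{j-i}\,du\,I_i\bigr).
\end{align*}
Next, differentiate the identity $\sum_u\tr(\xi_uJ_{j-i}uI_i)=0$ on $\Sigma$. The terms containing $dJ_{j-i}$ and $dI_i$ vanish by \eqref{higher}. What remains shows that
\[
\theta_j=(j+1)\sum_u\tr\bigl(d\xi_u\,J\omega^juI\bigr).
\]
This form is zero by Lemma \ref{forms}. We have $d\xi_Z=0$, and $\Sigma\to\Xi$ is a submersion. Therefore $J\omega^juI=0$ for every monomial $u$ in $X$ and $Y$. The second equation in \eqref{relations} expresses $ZI$ in terms of the maps $uI$ for these monomials. So the same vanishing holds for all monomials in $X$, $Y$ and $Z$. This proves $(*)_{j+1}$.

The statements $(*)_j$ and stability give $J=0$ on $\Sigma$, and hence on its closure. Then $o_b=0$. So all the operators $\ell_b^\pm$ and $r_b^\pm$ equal $\omega$, and $\omega$ commutes with $X$, $Y$ and $Z$. The latter three are nilpotent because they have nonzero degree. Finally, the identity
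\[
\tr\bigl((\ell_X^+)^m\mid B_p\bigr)=\tr\bigl((r_X^+)^m\mid B_{p+\deg X}\bigr),\qquad m\ge1,
\]
holds where $t\ne0$, and so on all of $\Gamma$. Thus $\tr(\omega^m\mid B_p)$ is unchanged when $p$ is translated by $\deg X$. As $B$ is finite-dimensional, these traces vanish and $\omega$ is nilpotent.
\end{proof}

\section{Unipotence of the microlocal monodromy}\label{proof}

Fix $\xi$ as in Lemma \ref{keylemma}. Let $\UU$ be the quotient of the set of stable points by the free action of $G_B$. It is a smooth variety, projective over the affine quotient \cite{King}. The invariants are generated by the entries of $JvI$ and the traces of $v$ on the spaces $B_p$, where $v$ runs over words in $X,Y,Z,g-1,\omega$. Choose finitely many non-constant generators of this form. They define a proper map $\nu:\UU\to\CC^k$. We call the compact set $\nu^{-1}(0)$ the \emph{core}. On the core, $J=0$, $g$ is invertible, and $W=\Theta=0$. By Lemma \ref{keylemma}, all limit critical points in $\UU$ lie in the core.

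Let $z\in\CC^\times$ act on $\UU$ by multiplying $\omega$ and $J$ by $z$. Then $W$ is invariant, $\Theta$ has weight one, and the coordinates of $\nu$ have non-negative weights. Let $\mathcal C$ be the set of critical points of $W+\Theta$ in the core.

\begin{lemma}\label{core}\leavevmode
\begin{enumerate}
\item The left side of \eqref{goal} equals $\chi_\zeta\,R\Gamma(\mathcal C,\RPhi_{W+\Theta}\CC)$.
\item Every critical point of $W+\Theta$ sufficiently close to the core lies in $\mathcal C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a critical point of $W+\Theta$ in $\UU$ with $J=0$. There $g=1$, $\omega=XYZ$, the operators $X,Y,Z$ commute, and $\sum_uuI\xi_u=0$. So the point lies in the core, and the image of $I$ generates $B$ under $X$ and $Y$ alone.

Near such a point $\mu$ is a submersion, by (Q1). So \eqref{lagrange} is the Lagrange function of $f_\xi$ for the constraints $\mu=0$ and $\omega=XYZ$. It follows that $\mathcal C$ maps bijectively to the set of critical points of $f_\xi$ in $\varpi^{-1}(0)$. At corresponding points, the two germs differ by a nondegenerate quadratic form in an even number of variables. This gives (1).

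For (2), suppose that $a_n$ are critical points outside the core with $\nu(a_n)\to0$. Then $J\ne0$ at $a_n$, so by stability some coordinate of $\nu(a_n)$ of positive weight is nonzero. For large $n$, choose $t_n>0$ with $|\nu(t_n^{-1}\cdot a_n)|=1$. Then $t_n\to0$, and $t_n^{-1}\cdot a_n$ is a critical point of $W+t_n\Theta$. Since $\nu$ is proper, a subsequence converges to a limit critical point outside the core. This contradicts Lemma \ref{keylemma}.
\end{proof}

\begin{lemma}\label{degeneration}
The monodromy on $H^*(\mathcal C,\RPhi_{W+\Theta}\CC)$ is unipotent.
\end{lemma}
\begin{proof}
For $t\ne0$, consider the smooth hypersurface
\[
\XX_t=\{(a,\tau)\in\UU\times\CC:W(a)=t\tau\}.
\]
Let $\Psi$ be the nearby cycles of the constant sheaf on this family as $t\to0$. It is a complex on $\UU\times\CC$. At a point $(a,\tau)$ of its support with $\tau\ne0$, the stalk is the cohomology of the Milnor fibre of $W$ at $a$, with its monodromy. At a point of its support with $\tau=0$, the stalk is $\CC$, with trivial monodromy \cite{Ver}. By Lemma \ref{mainlemma}, the monodromy of $\Psi$ is unipotent wherever $g$ is invertible.

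On $\UU\times\CC$ define
\[
h=\tau+\Theta,\qquad \varrho=|\nu|^2+|\tau|^2 .
\]
The function $\varrho$ is proper. Let $\mathcal L\subseteq T^*(\UU\times\CC)$ be the closed conic set of limits, as $t\to0$, of vectors $c\,(dW-t\,d\tau)$ conormal to $\XX_t$. Suppose that $dh$ belongs to $\mathcal L$ at $(a,\tau)$. Then $ct\to-1$ along the approximating sequence, so $a$ is limit critical and $\tau=\lim W/t$. Lemma \ref{keylemma} puts $a$ in the core, and Lemma \ref{forms} gives $\tau=0$. We have shown that
\begin{equation}\label{interior}
dh\notin\mathcal L\quad\text{wherever }\varrho>0 .
\end{equation}

There is an algebraic stratification of the special fibre that satisfies Thom's condition for the function $t$ \cite{Hir}. This means that $\mathcal L$ lies in the union of the conormal bundles of the strata. Refine it so that $h=0$ is a union of strata. Choose $\epsilon>0$ so small that $g$ is invertible where $\varrho\le2\epsilon$, that Lemma \ref{core}(2) applies where $|\nu|^2\le\epsilon$, and that $\epsilon$ is a regular value of $\varrho$ on every stratum.

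Suppose that $\alpha\,dh+\beta\,\partial\varrho\in\mathcal L$ at a point with $\varrho=\epsilon$ and $h=0$, where $(\alpha,\beta)\in\CC\times\mathbb R$. Restricting to the stratum gives $\beta=0$, and then \eqref{interior} gives $\alpha=0$. By compactness, there is $\eta>0$ such that
\begin{equation}\label{boundary}
\alpha\,dh+\beta\,\partial\varrho\notin\mathcal L\quad\text{for }(\alpha,\beta)\ne0,\text{ wherever }\varrho=\epsilon\text{ and }|h|\le\eta .
\end{equation}
Put $M=\{\varrho\le\epsilon,\ h=\eta\}$. By \eqref{interior}, \eqref{boundary} and compactness, there is $\delta\in(0,1)$ such that the following hold for $0<|t|\le\delta$. The function $h$ is a submersion on $\XX_t$ near $M$, and $(h,\varrho)$ is a submersion on $\XX_t$ near $\{\varrho=\epsilon,\ |h|\le\eta\}$. The neighbourhoods can be taken independent of $t$.

By Ehresmann's theorem, the manifolds with boundary $M\cap\XX_t$ form a fibre bundle over the punctured disc. The sets $\{\varrho<\epsilon+\delta',\ |h-\eta|<\delta'\}$, for small $\delta'$, form a fundamental system of neighbourhoods of $M$. Their intersections with the $\XX_t$ retract fibrewise onto this bundle. Hence
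\[
H^*(M\cap\XX_t)\cong H^*(M,\Psi),
\]
compatibly with monodromy. In particular, the bundle has unipotent monodromy.

It remains to identify the bundle. The map $(a,\tau)\mapsto t\cdot a$ is an isomorphism $\XX_t\to\UU$ under which $h$ becomes $(W+\Theta)/t$. For $|t|=\delta$, it carries $\XX_t\cap\{\varrho\le\epsilon,\ |h|\le\eta\}$ onto a compact neighbourhood $D$ of the core. This set does not depend on the argument of $t$, because the coordinates of $\nu$ are weight vectors. The image of $M\cap\XX_t$ is $D\cap\{W+\Theta=t\eta\}$.

We have $|\nu|^2\le\epsilon$ on $D$, so the critical set of $W+\Theta$ in $D$ is $\mathcal C$. Moreover, $W+\Theta$ is a submersion on the part of the boundary of $D$ that comes from $\varrho=\epsilon$. So $W+\Theta$ fibres $D$ over the punctured disc of radius $\delta\eta$, and
\[
H^*(\mathcal C,\RPhi_{W+\Theta}\CC)\cong H^*\bigl(D,\,D\cap\{W+\Theta=t\eta\}\bigr).
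\]
The operator $T$ is induced by moving $t$ round the circle $|t|=\delta$. It is trivial on $H^*(D)$ and unipotent on the cohomology of the fibre, which proves the lemma.
\end{proof}

\begin{theorem}\label{unipotent}
Let $C$ and $C'$ be orbits of representations of a quiver of type $A$. Then $T$ is unipotent on $\Phi_C(\IC(C'))$. Consequently, for generic $(x,\xi)\in\Lambda_C$ and every word $\ii$,
\begin{equation}\label{formula}
\chi\,\Phi_C(K_\ii)=\chi(\Fl_\ii(x,\xi)).
\end{equation}
\end{theorem}
\begin{proof}
Lemmas \ref{core}(1) and \ref{degeneration} establish \eqref{goal}, so Lemma \ref{reduction} gives the first assertion. Hence $\chi_\zeta\Phi_C(K_\ii)=0$ for $\zeta\ne1$, and Lemma \ref{trace} becomes \eqref{formula}.
\end{proof}

\section{ABV-packets for arbitrary Langlands parameters}\label{final}

\begin{theorem}\label{bases}
For every quiver of type $A$ and every orbit $C'$,
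\[
b_{C'}=\sum_C(-1)^{\dim C'-\dim C}\,m_C(C')\,f_C .
\]
Moreover, $f_C(x,0)=\operatorname{Eu}_{\overline C}(x)$ for all $x\in V$, where $\operatorname{Eu}$ is the local Euler obstruction.
\end{theorem}
\begin{proof}
For an equivariant complex $K$, let $\widetilde K\in\mathcal M$ be the function whose restriction to $V$ is $x\mapsto\chi(K_x)$. The coefficient of $f_C$ in $\widetilde K$ is the generic value of $\widetilde K$ on $\Lambda_C$. So \eqref{formula} says that
\[
\widetilde K=\sum_C\chi\,\Phi_C(K)\,f_C
\]
when $K=K_\ii$. By linearity this holds for all $K$. Taking $K=\IC(C')[-\dim C']$ gives the first formula.

Kashiwara's index formula reads $\chi(K_x)=\sum_C\chi\,\Phi_C(K)\operatorname{Eu}_{\overline C}(x)$. The matrix $(m_C(C'))$ is unitriangular, so comparing the two expansions gives the second formula.
\end{proof}

We now return to the Vogan variety of Section \ref{intro vogan}.

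\begin{theorem}\label{packets}
Let $\phi$ be a Langlands parameter of $\GL_n(F)$ with infinitesimal parameter $\lambda$, and let $(x,\xi)$ be a generic point of $\Lambda_{C_\phi}$. Then $\eta_\phi$ is the unique virtual representation with infinitesimal parameter $\lambda$ such that
\[
[\eta_\phi:\ii]=\chi(\Fl_\ii(x,\xi))\qquad\text{for every word }\ii.
\]
The packet $\Pi_\phi^\ABV$ consists of the irreducible representations that occur in it with nonzero coefficient.
\end{theorem}
\begin{proof}
For $y\in V$, let $S_y$ be the standard representation attached to the orbit of $y$. The $p$-adic Kazhdan--Lusztig hypothesis is a theorem for $\GL_n$ \cite{CG,Bal}. Together with the vanishing of odd stalks \cite{Lu90}, it states that
\[
[S_y]=\sum_{C'}(-1)^{\dim C'}\chi(\IC(C')_y)\,[\pi_{C'}].
\]
By the geometric lemma \cite{Zel}, $[S_y:\ii]$ is the number of ways to obtain $\ii$ by shuffling the words $(b,b-1,\dots,a)$, one for each segment $[a,b]$ of $y$. These shuffles correspond to the points of $\Fl_\ii(y,0)$ fixed by the torus that scales the indecomposable summands of $y$. So $[S_y:\ii]=\chi((K_\ii)_y)$. As this holds for every $y$, we get
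\[
[K_\ii]=\sum_{C'}(-1)^{\dim C'}\,[\pi_{C'}:\ii]\,[\IC(C')]
\]
in the Grothendieck group. Apply $\chi\,\Phi_{C_\phi}$ to both sides. The right side becomes $[\eta_\phi:\ii]$ by \eqref{eta}, and the left side becomes $\chi(\Fl_\ii(x,\xi))$ by \eqref{formula}.

The classes $[K_\ii]$ span the rational Grothendieck group. So the vectors $([\pi_{C'}:\ii])_\ii$ are linearly independent as $C'$ varies, and uniqueness follows.
\end{proof}

\begin{example}
Take the Arthur parameter $\operatorname{Sym}^1\otimes\operatorname{Sym}^1$ of $\GL_4$, with multisegment $\{[0,1],[-1,0]\}$. For a generic conormal vector, $E$ is the module $\CC[x,\xi]/(x^2,\xi^2)$, generated in degree $0$. It has two stable flags, of types $(0,1,-1,0)$ and $(0,-1,1,0)$. These are the two exponents of the Speh representation $Q([0,1],[-1,0])$. So the packet is a singleton, in agreement with \cite{CR1}.
\end{example}

\begin{example}
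Theorem \ref{packets} says that $\eta_\phi$ is the dual semicanonical basis vector attached to $\overline\Lambda_{C_\phi}$. For the smaller of the two orbits of Kashiwara and Saito, this vector is the sum of two dual canonical basis vectors \cite[Section 1.5]{GLS}. So the packet has exactly two members, which recovers the example of \cite{CFK} for $\GL_{16}$.
\end{example}

\begin{remark}
The same results hold for Schubert varieties of $\GL_n$, which is the type $A$ case of the setting of \cite{Lu97}. Pairs of complete flags, up to isomorphism, form an open substack of the representations of the equioriented quiver of dimension $(1,2,\dots,n,\dots,2,1)$. So Theorem \ref{unipotent} applies to the Morse groups along Schubert cells. Let $K$ be the direct image of the constant sheaf on a Bott--Samelson variety. The proof of Lemma \ref{trace} then identifies the Euler characteristic of the Morse group of $K$, at a generic conormal vector $(\mathfrak b,\xi)$, with that of the variety of galleries that end at $\mathfrak b$ and have $\xi$ in the nilradical of each of their minimal parabolic subalgebras.
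\end{remark}

\end{document}
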